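\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[theorem]
\numberwithin{equation}{section}

\title[The slowest bubbling rate in dimension five]{The slowest bubbling rate for five-dimensional heat equations with critical boundary or interior nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite-time blow-up for the heat equation in $\R^5_+$ with the boundary condition $-\partial_{x_5}u=|u|^{2/3}u$, and for $\partial_tu=\Delta u+|u|^{4/3}u$ in $\R^5$. We prove that either the energy tends to $-\infty$, or
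\[
\|u(\cdot,t)\|_{L^\infty}\ge c\,(T-t)^{-3}.
\]
In the second case all concentration takes place within distance $C(T-t)^2$ of finitely many points, and the final profile is bounded and H\"older continuous. If the profile vanishes at a blow-up point, the rate there is at least $(T-t)^{-6}$. Both rates are attained by known solutions. No assumption is made on sign or symmetry, or on the number, shape or nondegeneracy of the bubbles. The main tool is a quantitative Morse--Sard estimate for the non-analytic energy, which is uniform over bubble trees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper is concerned with the finite-time singularities of the boundary reaction problem
\begin{equation}\label{B}
\partial_tu=\Delta u\ \text{ in }\R^5_+\times(0,T),\qquad -\partial_{x_5}u=|u|^{\frac23}u\ \text{ on }\partial\R^5_+\times(0,T),
\end{equation}
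and of the Fujita equation
\begin{equation}\label{I}
\partial_tu=\Delta u+|u|^{\frac43}u\ \text{ in }\R^5\times(0,T).
\end{equation}
They are the gradient flows of the energies
\[
\frac12\int_{\R^5_+}|\nabla u|^2-\frac38\int_{\partial\R^5_+}|u|^{\frac83}
\qquad\text{and}\qquad
\frac12\int_{\R^5}|\nabla u|^2-\frac3{10}\int_{\R^5}|u|^{\frac{10}3}.
\]
The equations and the energies are invariant under $u\mapsto r^{3/2}u(rx,r^2t)$. Blow-up at time $T$ is of type I if $(T-t)^{3/4}\|u(\cdot,t)\|_{L^\infty}$ stays bounded, and of type II otherwise.

For subcritical powers, blow-up for the Fujita equation in $\R^n$ is of type I by Giga and Kohn \cite{GK87} and Giga, Matsui and Sasayama \cite{GMS}. Quittner \cite{Q} obtained the counterpart for positive solutions of the boundary problem in bounded domains.

For the critical power, Filippas, Herrero and Vel\'azquez \cite{FHV} predicted type II blow-up in dimensions $3\le n\le6$. Their rates for \eqref{I} are $(T-t)^{-3l-3}$, $l=0,1,\dots$, produced by a ground state concentrating at the scale $(T-t)^{2l+2}$. Del Pino, Musso and Wei \cite{DMW} realized the first rate and Harada \cite{H} the others, and Zhang and Zhao \cite{ZZ} combined different rates in one solution. For \eqref{B}, Wei, Ye, Zeng and Zhang \cite{WYZZ} constructed solutions with arbitrarily prescribed rates from this list at finitely many boundary points. Their paper is the starting point of the present one.

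Rigidity for the critical Fujita equation is best understood in high dimensions. For $n\ge7$, type II blow-up was excluded near the ground state by Collot, Merle and Rapha\"el \cite{CMR}, for nonnegative solutions by Wang and Wei \cite{WW}, and recently for all solutions by Miura, Takahashi and Zhou \cite{MTZ}; see also Kim and Merle \cite{KM}. It is also proved in \cite{MTZ} that for $n\ge6$ the energy of every blow-up solution tends to $-\infty$. Thus five is the highest dimension in which blow-up with bounded energy occurs.

In dimension five, Aryan \cite{A} proved that $\dot H^1$-bounded solutions of \eqref{I} decompose into bubbles. T.~Kim \cite{K} proved that a radial $\dot H^1$-bounded blow-up carries exactly one bubble, and left the law of its scale open. As far as we know, the only general bound on the scales has been $o(\sqrt{T-t})$, even in the radial case. It does not separate such a blow-up from the type I rate by any power of $T-t$.

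We show that the first rate found by gluing is the slowest one possible. The result is local.

\begin{theorem}\label{main}
Let $u$ be a classical solution of \eqref{B} or \eqref{I} for $|x-x_0|<r_0$, $T-r_0^2<t<T$, and suppose that $\partial_tu$ is square integrable on this set. If $x_0$ is a blow-up point at time $T$, then there is a constant $C$ such that the following hold for $0<T-t<1/C$.
\begin{enumerate}
\item\label{m1} $\displaystyle |u(x,t)|\le C\Big(1+\frac{(T-t)^3}{|x-x_0|^3}\Big)$ \ for \ $C(T-t)^2\le|x-x_0|\le 1/C$.
\item\label{m2} $\displaystyle \sup_{|x-x_0|\le C(T-t)^2}|u(x,t)|\ge C^{-1}(T-t)^{-3}$.
\item\label{m3} The final profile $u^*(x)=\lim_{t\uparrow T}u(x,t)$, $x\ne x_0$, extends to a $C^\alpha$ function near $x_0$, for every $\alpha<1$.
\item\label{m4} If $u^*(x_0)=0$, then \eqref{m1} and \eqref{m2} hold with $T-t$ replaced by $(T-t)^2$. In particular the rate is at least $(T-t)^{-6}$.
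\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ solve \eqref{B} or \eqref{I} with initial value in $\dot H^1\cap L^\infty$ and maximal time $T<\infty$. Then either the energy of $u(\cdot,t)$ tends to $-\infty$, or the blow-up set is finite and nonempty and Theorem \ref{main} applies at each of its points. In the second case
\[
\liminf_{t\uparrow T}\,(T-t)^3\|u(\cdot,t)\|_{L^\infty}>0,\qquad u^*\in\dot H^1\cap L^\infty,
\]
and $u$ continues past $T$ as a weak solution which is classical on some interval $(T,T')$.
\end{corollary}

\begin{remark}
The exponents are optimal. The solutions of \eqref{B} in \cite[Theorem 1.1]{WYZZ} have traces bounded in $L^{8/3}$, so their energy is bounded below. The choice $l=0$ gives the rate $(T-t)^{-3}$. The choice $l=1$ gives the rate $(T-t)^{-6}$ and $u=O(T-t)$ on $|x-x_0|=\sqrt{T-t}$, so that $u^*(x_0)=0$ by \eqref{hol} below. For \eqref{I} see \cite{DMW,H}.
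\end{remark}

\begin{remark}
Part \eqref{m3} is the analogue of Topping's conjecture \cite{To} on the continuity of the body map of the harmonic map flow; see \cite{RWW} for the case of isolated bubbles. We do not classify the faster rates, and we make no claim on the rate when the energy tends to $-\infty$.
\end{remark}

The two problems are treated together. For $n\ge3$, let either $\Pi=\R^n$ with Lebesgue measure $\mu$, or $\Pi=\{x_n=0\}$ with $\mu$ twice the surface measure. Set
\[
d=\dim\Pi,\qquad \kappa=d-n+2\in\{1,2\},\qquad q=p+1=\frac{2d}{n-2},\qquad f(u)=|u|^{p-1}u.
\]
After even reflection in the case \eqref{B}, both problems read
\begin{equation}\label{eq}
u_t=\Delta u+f(u)\mu\quad\text{in }\R^5 .
\end{equation}
The energy measure, the energy and its inner variation along a vector field $X$ are
\begin{gather*}
e(u)=\tfrac12|\nabla u|^2dx-\tfrac1q|u|^q\mu,\qquad E(u)=\int e(u),\\
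S_u(X)=\int\Big(\frac12|\nabla u|^2\dv X-\nabla u\cdot DX\,\nabla u\Big)dx-\frac1q\int|u|^q\dv_\Pi X\,d\mu .
\end{gather*}
Vector fields are always $C^1$ and tangent to $\Pi$ along $\Pi$. We call $u\in\dot H^1(\R^n)$ \emph{$\delta$-stationary} if
\[
\|E'(u)\|_{\dot H^{-1}}\le\delta\qquad\text{and}\qquad |S_u(X)|\le\delta\|DX\|_{L^\infty}\ \text{ for all }X .
\]
The key to Theorem \ref{main} is the following elliptic estimate, valid in all dimensions.

\begin{prop}\label{sard}
Given $n\ge3$ and $\Lambda,\eps>0$, there is $C$ such that for every $\delta\in(0,1)$ the set
\[
\{E(u):\ \|\nabla u\|_{L^2}\le\Lambda,\ u\text{ is $\delta$-stationary}\}
\]
is covered by $C\delta^{-\eps}$ intervals of length $\delta$.
\end{prop}

\textbf{Main difficulties and novelties.}

$\bullet$ Sign-changing steady states are not classified and are not known to be nondegenerate, so no modulation equations are available. We measure the whole cluster of bubbles by the second moment of $e(u)$, corrected by a multiple of $\int u^2$. This quantity is taken from \cite{MTZ}, which builds on Waldron's work \cite{W} on the Yang--Mills flow. It decreases at the rate $\int|x|^2u_t^2$. The tail $|x|^{2-n}$ of a bubble is square integrable against $|x|^2$ only if $n\ge7$. The divergence is logarithmic for $n=6$, but for $n=5$ a power is lost. Hence slow changes in the shape of the bubbles could shrink the cluster at very little cost in energy.

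$\bullet$ A \L ojasiewicz--Simon inequality, as in \cite{Si,RWW,JXZ}, would exclude such a drift. But $f$ has only finitely many derivatives at $u=0$, and the bubbles may change sign and form arbitrary trees. We use Proposition \ref{sard} instead. The flow can be slow only while its energy crosses a very small set, and this bounds the weighted dissipation.

$\bullet$ The classical Sard theorem needs more derivatives than $E$ has. Following Yomdin \cite{Y,YC}, we replace smoothness by good semialgebraic approximation. The task is to produce that approximation for an implicitly defined family of functions. We do so by two nested iterations of bounded length. The inner one is local in space, which is what keeps the number of semialgebraic pieces below $\delta^{-\eps}$.

\textbf{Notations:}
\begin{itemize}
\item $Q_r(x,t)=B_r(x)\times(t-r^2,t)$, $B_r=B_r(0)$ and $Q_r=Q_r(0,0)$.
\item $\|\cdot\|_s$ is the norm of $L^s(\mu)$, while $\|\cdot\|_{L^s}$ refers to Lebesgue measure on $\R^n$. We put $q'=q/p$.
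\item $\chi$ is a smooth radial cut-off with $\1_{B_1}\le\chi\le\1_{B_2}$, and $\chi_r=\chi(\cdot/r)$.
\item $\Gamma$ is the heat kernel of $\R^5$, extended by zero to negative times, and $*$ is space-time convolution.
\item $a\lesssim b$ means $a\le Cb$. The dependence of $C$ is specified in each section.
\end{itemize}

Section \ref{s2} collects local estimates. Section \ref{s3} proves Proposition \ref{sard}, and Section \ref{s4} uses it to reduce the size of the region of concentration. Section \ref{s5} estimates the solution outside that region. Section \ref{s6} combines the two by induction over dyadic times. The appendices contain the semialgebraic lemmas and the convolution estimates.

\section{Preliminary}\label{s2}

Except in Section \ref{s3} and Appendix \ref{A} we take $n=5$. Then $d=3+\kappa=3q/2$, and $(d,p)$ is $(4,\frac53)$ or $(5,\frac73)$.

\subsection{Identities and regularity}
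For a solution of \eqref{eq} and compactly supported $\phi\in C^2$ and $X$, integration by parts gives
\begin{align}
\frac d{dt}\int\phi\,e(u)&=-\int\phi u_t^2-\int u_t\nabla\phi\cdot\nabla u,\label{id1}\\
\int\phi uu_t&=\int\phi|u|^qd\mu-\int\phi|\nabla u|^2+\frac12\int u^2\Delta\phi,\label{id2}\\
\int\phi\,e(u)&=\Big(\frac12-\frac1q\Big)\int\phi|\nabla u|^2+\frac1{2q}\int u^2\Delta\phi-\frac1q\int\phi uu_t,\label{id3}\\
\int u_t\,X\cdot\nabla u&=S_u(X).\label{id4}
\end{align}
We use the interior and oblique derivative estimates of \cite{L} in the following form. If $|u|\le A\le K\rho^{-3/2}$ in $Q_\rho(x,t)$, then in $\overline{Q_{\rho/2}(x,t)}$, on each side of $\Pi$,
\begin{equation}\label{reg}
\rho|\nabla u|+\rho^2|u_t|\le C(K)A,\qquad u_t^2\le C(K)\rho^{-7}\iint_{Q_\rho(x,t)}u_t^2 .
\end{equation}

\subsection{Consequences of small dissipation}
The first lemma is a variant of the $\eps$-regularity theorem of \cite{CDZ}.

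\begin{lemma}\label{epsreg}
There are absolute constants $\eps_0,C>0$ with the following property. Let $u$ solve \eqref{eq} in $\overline{Q_2(z,0)}$ and let $\eps\le\eps_0$. Suppose that $\iint_{Q_2(z,0)}u_t^2\le\eps$, and that at some time in $[-4,0]$
\[
\int_{B_2(z)}u^2\le\eps,\qquad\int\chi^2(\cdot-z)\,e(u)\le\eps .
\]
Then $|u|\le C\sqrt\eps$ in $Q_{1/4}(z,0)$.
\end{lemma}

\begin{proof}
Let $\phi=\chi^2(\cdot-z)$ and $Y^2=\iint\phi|\nabla u|^2$. At all times we have $\int_{B_2(z)}u^2\lesssim\eps$, and $\int\phi\,e(u)\le C(\eps+\sqrt\eps\,Y)$ by \eqref{id1}. Integrating \eqref{id3} and then \eqref{id2} in time gives
\begin{equation}\label{int}
Y^2+\iint\phi|u|^qd\mu\,dt\lesssim\eps .
\end{equation}

Let $x_1\in\Pi\cap B_{3/4}(z)$ and $t_1\in[-1,0]$. Take a cut-off $\zeta$ supported in $B_1(z)$ and equal to $1$ on $B_{7/8}(z)$. Put $h=t_1-t$, $G=\zeta^2e^{-|x-x_1|^2/4h}$ and $Z_{x_1}=(x-x_1)\cdot\nabla u+\frac32u$. The Giga--Kohn identity \cite{GK85}, which follows in both cases from \eqref{id1}, \eqref{id2} and \eqref{id4}, reads
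\[
\frac d{dt}\Big(\int G\,e(u)+\frac3{8h}\int Gu^2\Big)=-\int G\Big(u_t-\frac{Z_{x_1}}{2h}\Big)^2+\text{terms containing }\nabla\zeta .
\]
By \eqref{int}, the last terms have $L^1_t$ norm $O(\eps)$, and the bracket on the left is $O(\eps)$ at some time in $[-4,-3]$. The bracket tends to $0$ as $t\uparrow t_1$. Hence, for $\rho$ below an absolute constant,
\[
\rho^{-4}\int_{t_1-2\rho^2}^{t_1-\rho^2}\int_{B_{10\rho}(x_1)}Z_{x_1}^2\lesssim\eps .
\]
Let $x_1\in\Pi\cap B_{2/3}(z)$. Comparing the centres $x_1$ and $x_1+\rho e_i$, we get the same bound on $B_{9\rho}(x_1)$ for $\rho\,\partial_iu$, $i\le4$, and therefore for $(x-x_1)_5\partial_5u+\frac32u$. Since $\int_{-\rho}^\rho v(sv'+\frac32v)\,ds\ge\int_{-\rho}^\rho v^2ds$, it holds for $u$ on $B_\rho(x_1)$. Using the smallness of $u_t$ again,
\begin{equation}\label{morrey}
\rho^{-2}\int_{B_\rho(x_1)}u(x,t_1)^2dx\lesssim\eps .
\end{equation}
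Off $\Pi$ the function $u$ is caloric. So the local maximum estimate extends \eqref{morrey} to all $(x_1,t_1)\in\overline{Q_{1/2}(z,0)}$.

Finally, let $\mathsf d$ be the parabolic distance to the parabolic boundary of $Q_{1/2}(z,0)$. At a maximum point $(x_1,t_1)$ of $\mathsf d^{3/2}|u|$ put $A=|u|$ and $\lambda=\min\{\mathsf d/2,A^{-2/3}\}$. Then $|u|\le3A$ in $Q_\lambda(x_1,t_1)$, so \eqref{reg} gives $|u(\cdot,t_1)|\ge A/2$ in $B_{c\lambda}(x_1)$. By \eqref{morrey}, $\lambda^3A^2\lesssim\eps$. For small $\eps$ this forces $\lambda=\mathsf d/2$, and then $\mathsf d^{3/2}A\lesssim\sqrt\eps$.
\end{proof}

\begin{lemma}\label{bdd}
If $u$ solves \eqref{eq} in some $Q_r$ and $u_t\in L^2(Q_r)$, then $u(\cdot,t)$ is bounded in $H^1$ near $0$ as $t\uparrow0$.
\end{lemma}

\begin{proof}
Constants may depend on $u$ here. After rescaling, $\iint_{Q_2}u_t^2\le\eps_0$. Let $\phi=(1-|x|^2)_+^2$ and $Y(t)^2=\int\phi^2|\nabla u|^2$. The argument for \eqref{int} shows that $\int_{-1}^0Y^2dt<\infty$, so $\int\phi^2e(u)$ is bounded. By \eqref{id3},
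\[
Y^2\lesssim1+\Big|\int\phi^2uu_t\Big| .
\]
Fix $t\in(-1,0)$ and put $g=|\nabla u|^2+|u|^{10/3}$. For $x\in B_1$ let $r(x)$ be the largest $r\le(1-|x|)/2$ with $\int_{B_r(x)}g\le\eps_1$, where $\eps_1$ is a small absolute constant. The function $r$ is $1$-Lipschitz. Lemma \ref{epsreg} and \eqref{reg} give $u_t(x,t)^2\lesssim r(x)^{-7}\iint_{Q_{r(x)/8}(x,t)}u_t^2$. Hence $\int_{B_1}r^2u_t^2\,dx\lesssim1$ by Fubini's theorem.

By the definition of $r$, the function $(\phi/r)^5$ is bounded by a constant plus a multiple of the maximal function of $\phi^5g$. Also $\int\phi^5g\lesssim(1+Y)^{10/3}$. Thus $\|\phi^2r^{-2}\|_{L^{5/2,\infty}}\lesssim(1+Y)^{4/3}$. The embedding $\dot H^1\subset L^{10/3,2}$ now gives $\int\phi^4u^2r^{-2}\lesssim(1+Y)^{10/3}$. By Cauchy--Schwarz, $Y^2\lesssim(1+Y)^{5/3}$, so $Y$ is bounded.
\end{proof}

\subsection{Normalization}\label{norm}
Let $u$ be as in Theorem \ref{main}. Then $x_0\in\Pi$, since a caloric function that is bounded in $L^2$ does not blow up. We translate $(x_0,T)$ to $(0,0)$ and replace $u$ by $r^{3/2}u(rx,r^2t)$ with $r$ small. In this subsection and in Sections \ref{s5} and \ref{s6}, $o(1)$ refers to $r\to0$.

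By Lemma \ref{bdd}, the norms $\|\nabla u\|_{L^2}$, $\|u\|_{L^{10/3}}$ and $\|u\|_q$ over $B_8$ are at most some $\Lambda$, independent of $r$ and of $t\in(-64,0)$. By \eqref{id1}, $e(u(t))$ converges weakly to a finite signed measure $\nu$ as $t\uparrow0$. With $\mathcal D(t)=\int_t^0\int_{B_8}u_t^2$,
\begin{equation}\label{nu}
\Big|\int\phi\,e(u(t))-\int\phi\,d\nu\Big|\le\|\phi\|_{L^\infty}\mathcal D(t)+\Lambda\|\nabla\phi\|_{L^\infty}\big(|t|\mathcal D(t)\big)^{1/2}.
\end{equation}
Moreover $u(\cdot,t)\to u^*$ in $L^2$, and $u^*\in L^{10/3}$. By scaling and interpolation,
\begin{equation}\label{small}
\omega:=\iint_{Q_8}u_t^2+|\nu|(B_8\setminus\{0\})=o(1),\qquad\sup_{-64<t<0}\|u(\cdot,t)\|_{L^3(B_8)}=o(1).
\end{equation}
Lemma \ref{epsreg} together with \eqref{nu} and \eqref{reg} gives, for every fixed $a>0$,
\begin{equation}\label{away}
\sup\{|u|+|\nabla u|:\ a\le|x|\le3,\ -4\le t<0\}=o(1).
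\end{equation}
The same lemma at $z=0$ shows that $e_0:=\nu(\{0\})>0$, because $0$ is a blow-up point.

\section{Proof of Proposition \ref{sard}}\label{s3}

Here $n\ge3$ and $\sigma=\frac{n-2}2$, so that $\sigma(p-1)=\kappa$. We may assume that $\delta$ is small. In the first two subsections all constants depend only on $n$ and $\Lambda$. We fix $\eta,\beta>0$ small, depending only on $n$.

\subsection{Splitting of bubble trees}

\begin{lemma}\label{frames}
There is $C_1$ such that every $u$ with $\|\nabla u\|_{L^2}\le\Lambda$ admits $J\le C_1$ balls $B^j=B_{\lambda_j}(x_j)\cap\Pi$, with $x_j\in\Pi$ and $\lambda_j\in2^{\mathbb Z}$, for which
\begin{equation}\label{fr}
\Big\|\Big(|u|-C_1\sum_j\lambda_j^{-\sigma}\1_{B^j}\Big)_+\Big\|_q\le\eta,\qquad\int_{B^j}|u|\,d\mu\ge C_1^{-1}\lambda_j^{d-\sigma}.
\end{equation}
Suppose also that $\|E'(u)\|_{\dot H^{-1}}\le\delta$. Let $z\in\Pi$ and $\phi=\varphi(|x-z|)$, where $0<\varphi\le1$ and $|s\varphi'(s)|\le\beta\varphi(s)$. Then
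\begin{equation}\label{agmon}
\|\nabla(\phi u)\|_{L^2}\lesssim\delta+\max_j\varphi(t_j),\qquad t_j:=|x_j-z|+\lambda_j .
\end{equation}
\end{lemma}

\begin{proof}
We use G\'erard's theorem \cite{G}. A bounded sequence $u_k$ in $\dot H^{\kappa/2}(\Pi)$ has a subsequence with at most countably many nonzero weak limits $U_j$ of rescalings $\lambda_{j,k}^{\sigma}u_k(x_{j,k}+\lambda_{j,k}\,\cdot)$, such that
\[
\lim_{J\to\infty}\limsup_{k\to\infty}\Big\|u_k-\sum_{j\le J}\lambda_{j,k}^{-\sigma}U_j\Big(\frac{\cdot-x_{j,k}}{\lambda_{j,k}}\Big)\Big\|_q=0 .
\]
Approximating finitely many $U_j$ by bounded functions of compact support, we obtain \eqref{fr} with one constant for all large $k$ in the subsequence. A uniform $C_1$ follows by contradiction.

Testing $E'(u)$ with $\phi^2u$ gives
\[
\|\nabla(\phi u)\|_{L^2}^2\le\int|\nabla\phi|^2u^2dx+\int|u|^{p-1}(\phi u)^2d\mu+C\delta\|\nabla(\phi u)\|_{L^2}.
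\]
The first term on the right is absorbed by Hardy's inequality. By \eqref{fr}, the second is at most
\[
C(n)\eta^{p-1}\|\phi u\|_q^2+C\sum_j\lambda_j^{-\kappa}\int_{B^j}\phi^2u^2d\mu ,
\]
and its first part is absorbed by the Sobolev inequality. On $B^j$ we have $\phi\le\varphi(t_j)(t_j/|x-z|)^\beta$. For $\beta<\kappa/2$, H\"older's inequality bounds the $j$-th summand by $C\varphi(t_j)^2$.
\end{proof}

Put $d_{ij}=|x_i-x_j|+\lambda_i+\lambda_j$. We call $u$ \emph{connected} if $J\ge1$ and $d_{ij}\le\delta^{-C_2}\lambda_i$ for all $i,j$.

\begin{lemma}\label{split}
If $C_2$ is large, it suffices to prove Proposition \ref{sard} for connected functions.
\end{lemma}

\begin{proof}
If $J=0$, then \eqref{agmon} with $\phi=1$ gives $E(u)=O(\delta^2)$. Suppose that $d_{ij}>\delta^{-C_2/2}\lambda_i$ for some $i,j$, and take $z=x_i$. By the pigeonhole principle there is $\rho\in(t_i,t_j)$ such that $\varphi(s)=\min\{s/\rho,\rho/s\}^\beta$ satisfies $\varphi(t_l)\le\delta$ for all $l$. By \eqref{agmon}, the norms $\|\nabla u\|_{L^2}$, $\rho^{-1}\|u\|_{L^2}$ and $\|u\|_q$ over $\{\rho\le|x-z|\le2\rho\}$ are $O(\delta)$.

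Let $\zeta=\chi_\rho(\cdot-z)$, $u'=\zeta u$ and $u''=u-u'$. Then $E'(u')=\zeta E'(u)+O(\delta)$ and $E'(u'')=(1-\zeta)E'(u)+O(\delta)$. For $\|DX\|_{L^\infty}\le1$,
\[
S_{u'}(X)=S_u\big(\zeta(X-X(z))\big)+O(\delta^2),\qquad S_{u''}(X)=S_u(X)-S_{u'}(X)+O(\delta^2).
\]
So $u'$ and $u''$ are $C\delta$-stationary. Both $E$ and $\|\nabla\cdot\|_{L^2}^2$ split up to $O(\delta^2)$.

We have $u'=u$ on $B^i$, and $u''=u$ on all but a vanishing fraction of $B^j$. By \eqref{fr}, both pieces have norm at least $c>0$, and hence at most $\Lambda$. The splitting therefore stops after a bounded number of steps. Up to $O(\delta^2)$, $E(u)$ is a sum of boundedly many energies of connected $C\delta$-stationary functions. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Normalization and covering}
Let $u$ be connected and $\delta$-stationary. By invariance we take $x_1=0$ and $\lambda_1=1$. We use three auxiliary scales
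\[
\delta_i=\delta^{\eps_i},\qquad 0<\eps_3\ll\eps_2\ll\eps_1\ll\eps .
\]
The \emph{type} of $u$ consists of $J$, the $\lambda_j$, the integers $k_{ij}=\lfloor\log_2d_{ij}\rfloor$, and the cubes of the grid $\delta_1\mathbb Z^d$ that contain the points $2^{-k_{ij}}(x_i-x_j)$. There are at most $(|\ln\delta|/\delta_1)^C$ types.

Fix a type. From now on $x_j$, $B^j$, $d_{ij}$ belong to one reference function of this type. On $\Pi$ define
\[
w_j=(\lambda_j^2+|x-x_j|^2)^{1/2},\qquad w=\min_jw_j,\qquad\theta_j=\frac{w_j^{-2}}{\sum_iw_i^{-2}},\qquad X_b=\sum_j\theta_jb_j,\qquad\Phi_b=\mathrm{id}+X_b .
\]
Here $b=(b_j)\in\Pi^J$ with $b_1=0$. By John's theorem we may use linear coordinates for $b$ whose Euclidean norm $|b|$ is comparable to $\max|b_i-b_j|/d_{ij}$. Since $|\nabla^k\theta_j|\le C_kw^{2-k}w_j^{-2}$ and $d_{ij}\lesssim w_i+w_j$,
\begin{equation}\label{X}
|\nabla^kX_b|\le C_k|b|\,w^{1-k}\quad(k\ge1),\qquad|X_b-b_j|\lesssim|b|\,w_j .
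\end{equation}
In particular $\Phi_b$ is uniformly bi-Lipschitz for $|b|\le c$. We denote its Jacobian by $\mathcal J_b$.

If $u$ has the given type and centres $x_j'$, we put $b_j=x_j'-x_j$ and $\bar u=u\circ\Phi_b$ on $\Pi$. Then $|b|\lesssim\delta_1$. By \eqref{X}, the function $w_j$ built from $x_j'$, composed with $\Phi_b$, equals $(1+O(\delta_1))w_j$. Apply \eqref{agmon} with $\varphi=\min\{1,\rho/s\}^\beta$ and with $\varphi=\min\{1,s/\rho\}^\beta$. For a cube $\Omega\subset\Pi$ centred at $0$, of dyadic side $\sim\delta^{-C}$, we obtain
\begin{equation}\label{pull}
\begin{gathered}
\Big\|\Big(|\bar u|-C_1\sum_j\lambda_j^{-\sigma}\1_{2B^j}\Big)_+\Big\|_q\le2\eta,\qquad\|\bar u\1_{\Pi\setminus\Omega}\|_q\lesssim\delta,\\
\|\bar u\1_{B_{sw(x)}(x)}\|_q\lesssim s^\beta+\delta\qquad(x\in\Pi,\ s>0).
\end{gathered}
\end{equation}
From now on functions are restricted to $\Omega$, and $\|\cdot\|$ is the norm of $L^q(\Omega,\mu)$. With $I(x)=c_n|x|^{2-n}$ the Newtonian kernel, set
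\begin{gather*}
\mathcal K_bg(x)=\int_\Omega k_b(x,y)g(y)\,d\mu(y),\qquad k_b(x,y)=I\big(\Phi_b(x)-\Phi_b(y)\big)\mathcal J_b(y),\\
\mathcal E(b,v)=\int_\Omega\Big(\frac pq|v|^q-\frac12f(v)\,\mathcal K_bf(v)\Big)\mathcal J_b\,d\mu .
\end{gather*}
By \eqref{X}, for $i\le2$,
\begin{equation}\label{ker}
|\nabla_x^k\partial_b^ik_b(x,y)|\le C_k|x-y|^{2-n}\min\{|x-y|,w(x)\}^{-k}.
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, $\mathcal K_b$ and its first two derivatives in $b$ are bounded from $L^{q'}$ to $L^q$. Also
\begin{equation}\label{dE}
\partial_v\mathcal E(b,v)[z]=\int_\Omega\big(v-\mathcal K_bf(v)\big)f'(v)z\,\mathcal J_b\,d\mu .
\end{equation}

We claim that
\begin{equation}\label{crit}
\|\bar u-\mathcal K_bf(\bar u)\|+|\partial_b\mathcal E(b,\bar u)|+|\mathcal E(b,\bar u)-E(u)|\lesssim\delta .
\end{equation}
By \eqref{pull} we may replace $\Omega$ by $\Pi$. The first term is then controlled by $\|E'(u)\|_{\dot H^{-1}}$. For a unit vector $b'$ put $Y=X_{b'}\circ\Phi_b^{-1}$, extended constantly in the direction normal to $\Pi$, and $u_s=u\circ(\mathrm{id}+sY)^{-1}$. Changing variables and expanding the square give
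\[
\mathcal E(b+sb',\bar u)=E(u_s)-\tfrac12\|E'(u_s)\|_{\dot H^{-1}}^2 .
\]
The derivative of $E(u_s)$ at $s=0$ is $S_u(Y)=O(\delta)$. Changing variables in the test function shows that $\|E'(u_s)\|_{\dot H^{-1}}=\|E'(u)\|_{\dot H^{-1}}+O(s)$. This proves \eqref{crit}.

\begin{lemma}\label{cover}
For each type there is a space $\mathcal W\subset L^q(\Omega)$ of dimension at most $C$ with the following property. If $\bar u,\bar u'$ come from functions of this type and $|V|\le p(|\bar u|^{p-1}+|\bar u'|^{p-1})$, then the operator $z\mapsto\mathcal K_0(Vz)$ on $L^q(\Omega)$ is within $\frac1{100}$ of an operator with range in $\mathcal W$. Moreover, the functions $\bar u$ of this type can be divided into $\delta_1^{-C}$ classes of diameter $O(\delta_1)$.
\end{lemma}

\begin{proof}
By \eqref{pull}, $V=V_0+\sum_jV_j$ with $\|V_0\|_{q/(p-1)}\le C(n)\eta^{p-1}$ and $|V_j|\le C\lambda_j^{-\kappa}\1_{2B^j}$. The contribution of $V_0$ has small norm. Convolution with $I$ is compact from $L^q(B_2\cap\Pi)$ to $L^q(\Pi)$, so it is a norm limit of operators of finite rank. Rescaling one good approximant to each ball gives $\mathcal W$.

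By \eqref{crit}, $\bar u-\bar u'=\mathcal K_0(V(\bar u-\bar u'))+O(\delta_1)$ for such a $V$. So a set of these functions with diameter $t\ge C\delta_1$ lies within $t/50$ of a ball of radius $2t$ in a translate of $\mathcal W$. It is therefore the union of boundedly many sets of diameter at most $t/2$. Iterating $O(|\ln\delta_1|)$ times, as in the usual dimension estimate for attractors, gives the classes.
\end{proof}

Altogether there are at most $\delta^{-C\eps_1}$ classes, with $C$ independent of $\eps_1$. It remains to cover the energies of one class by $O(\delta^{-\eps_1})$ intervals of length $\delta$. Fix a class and a member $(b_0,\bar u_0)$. Below, multiplicative constants may also depend on $\eps_1,\eps_2,\eps_3$.

\subsection{Two iterations of bounded length}
Partition $\Omega$ into the maximal dyadic cubes $P$ with $\operatorname{diam}P\le\delta_2\delta_3\inf_Pw$. Since $w$ is $1$-Lipschitz, their number is
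\[
\lesssim(\delta_2\delta_3)^{-d}\int_\Omega w^{-d}d\mu\lesssim(\delta_2\delta_3)^{-d}|\ln\delta| .
\]
Let $x_P$ be the centre of $P$. Let $P^*$ be the union of the $O(\delta_3^{-d})$ cubes that meet $B_{\delta_2w(x_P)}(x_P)$. Let $\mathcal V$ be the space of functions that are polynomials of degree at most $1/\eps_3$ on each $P$, with the basis of monomials scaled to the cubes. For $x\in P$ put
\[
\mathcal N_bg(x)=\int_{P^*}k_b(x,y)g(y)\,d\mu(y),\qquad\mathcal F_bg(x)=\int_{\Omega\setminus P^*}k_b^P(x,y)g(y)\,d\mu(y),
\]
where $k_b^P(\cdot,y)$ is the Taylor polynomial of $k_b(\cdot,y)$ at $x_P$ of degree $\lfloor1/\eps_3\rfloor$. Then $\mathcal F_b$ takes values in $\mathcal V$. By \eqref{ker},
\[
\|\mathcal K_b-\mathcal N_b-\mathcal F_b\|_{L^{q'}\to L^q}\lesssim\delta .
\]
Again by \eqref{ker}, the maps $(b,v)\mapsto\mathcal N_bf(v)$ and $(b,v)\mapsto\mathcal F_bf(v)$ are bounded in $C^{1,\alpha}$ on bounded sets, uniformly in $\delta$, where $\alpha=\min\{1,p-1\}$. Applying the Hardy--Littlewood--Sobolev inequality on a boundedly overlapping family of balls of radius $\sim\delta_2w$ gives
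\begin{equation}\label{near}
\|\mathcal N_b(f'(v)z)\|\lesssim\sup_x\|v\1_{B_{C\delta_2w(x)}(x)}\|^{p-1}\,\|z\| .
\end{equation}

\emph{The inner iteration.} Let $\beta_1=\beta\alpha^2/2$ and $k_2=\lceil1/(\beta_1\eps_2)\rceil$. For $v\in\mathcal V$ define
\begin{equation}\label{inner}
u^{(0)}=v,\qquad u^{(j+1)}=v+\mathcal N_bf(u^{(j)}),\qquad\Psi_b(v)=u^{(k_2)},\qquad G_b(v)=\mathcal F_bf(\Psi_b(v))\in\mathcal V .
\end{equation}
For a member $(b,\bar u)$ of the class put $\bar v=\mathcal F_bf(\bar u)$, so that $\bar u=\bar v+\mathcal N_bf(\bar u)+O(\delta)$. By \eqref{pull} and \eqref{near}, $\|\bar u-\bar v\|\le C\delta_2^{\beta\alpha}$, and $\mathcal N_bf$ has Lipschitz constant at most $\delta_2^{\beta_1}$ on the ball of this radius about $\bar u$. Hence, as $\delta\to0$,
\begin{equation}\label{track}
\Psi_b(\bar v)=\bar u+O(\delta),\qquad G_b(\bar v)=\bar v+O(\delta),\qquad DG_b(\bar v)=\mathcal K_0\big(f'(\bar u)\,\cdot\,\big)+o(1)\ \text{ on }\mathcal V .
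\end{equation}

\emph{The outer iteration.} Let $L=DG_{b_0}(\bar v_0)$. By \eqref{track} and Lemma \ref{cover}, there is a linear map $\mathcal B:\mathcal V\to\mathcal W$ with $\|L-\mathcal B\|\le\frac12$. Thus $z\mapsto(z-Lz,\mathcal Bz)$ is uniformly bounded below as a map $\mathcal V\to\mathcal V\times\mathcal W$. Its range has codimension $\dim\mathcal W\le C$. By Auerbach's lemma it has a left inverse $\mathcal A$ of bounded norm.

Let $k_1=\lceil1/(\alpha\eps_1)\rceil$. Use John coordinates on $\mathcal W$ as well, and let $a=(b,\xi)$, $\xi\in\mathcal W$, range over a small fixed cube $\mathcal Q\subset\R^N$ centred at $0$. Here $N\le C(n,\Lambda)$. Define
\begin{equation}\label{outer}
v^{(0)}=\bar v_0,\qquad v^{(j+1)}=v^{(j)}-\mathcal A\big(v^{(j)}-G_b(v^{(j)}),\ \mathcal B(v^{(j)}-\bar v_0)-\xi\big),\qquad u_a=\Psi_b(v^{(k_1)}).
\end{equation}
The map $a\mapsto u_a$ is a composition of boundedly many maps, so it is bounded in $C^1(\mathcal Q;L^q)$ uniformly in $\delta$.

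For a member $(b,\bar u)$ choose $\xi=\mathcal B(\bar v-\bar v_0)$. The errors $z_j=v^{(j)}-\bar v$ satisfy $\|z_0\|\lesssim\delta_1$, and by \eqref{track}
\[
z_{j+1}=\mathcal A\big(G_b(v^{(j)})-G_b(\bar v)-Lz_j+O(\delta),\,0\big),\qquad\text{so}\qquad\|z_{j+1}\|\lesssim\delta_1^\alpha\|z_j\|+\delta .
\]
Hence $u_a=\bar u+O(\delta)$. Now put
\[
g(a)=\mathcal E(b,u_a),\qquad h(a)=\|u_a-\mathcal K_bf(u_a)\|+|(\partial_b\mathcal E)(b,u_a)| .
\]
Then $h$ is uniformly Lipschitz, and $|\nabla g|\lesssim h$ by \eqref{dE}. By \eqref{crit}, every energy of the class is within $O(\delta)$ of the set $g(\{h\le C\delta\})$.

\subsection{Counting semialgebraic pieces}
We use the notion of \emph{order} from Appendix \ref{A}. Here $c$ denotes constants that depend only on $N+2d$, and hence not on the $\eps_i$.

The power $p$ is rational, and the kernels $k_b$, $k_b^P$, $\partial_bk_b$ are semialgebraic in $(b,x,y)$ with bounded complexity. All sizes of cubes lie between $\delta^C$ and $\delta^{-C}$. Hence the iterates, the matrices of $\mathcal A$ and $\mathcal B$, and the Lipschitz constants of the maps \eqref{inner} in the supremum norm are bounded by powers of $1/\delta$. For the same reason, removing the region $|x-y|\le\delta^{L'}$ from a singular integral causes an error below any given power of $\delta$, if $L'$ is large. So Lemma \ref{rules} applies to all the operations above.

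Suppose first that the coordinates of $v=v(a)$ are moderate semialgebraic functions of bounded complexity. Then $u^{(0)}\1_P$ has bounded complexity in $(a,x)$. The function $u^{(j+1)}\1_P$ is built from $v\1_P$ and from only $O(\delta^{-d\eps_3})$ of the functions $u^{(j)}\1_{P'}$. By induction, $u^{(j)}\1_P$ has order at most $c^j\eps_3$. Since $k_2$ does not depend on $\eps_3$, we can choose $\eps_3$ with $c^{k_2}\eps_3\le\eps_2$. There are at most $\delta^{-3d\eps_2}$ cubes. So $\Psi_b(v)$, the coordinates of $G_b(v)$, and the expression that defines $h$ in terms of $\Psi_b(v)$ all have order at most $c\eps_2$.

By Lemma \ref{rules}(i) and (iv), the coordinates of $v^{(j)}(a)$ in \eqref{outer} therefore have order at most $c^j\eps_2$, and $h$ has order at most $c^{k_1+1}\eps_2$. Since $k_1$ does not depend on $\eps_2$, we can choose $\eps_2$ with $c^{k_1+2}\eps_2\le\eps_1$. Lemma \ref{values} then covers $g(\{h\le C\delta\})$ by $O(\delta^{-\eps_1})$ intervals of length $\delta$. This proves Proposition \ref{sard}. \qed

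\section{Reduction of the concentration scale}\label{s4}

\begin{prop}\label{reduce}
Let $u$ be normalized as in Subsection \ref{norm}. Given $K\ge1$ and $\eta,\theta\in(0,1)$, there is $\eps=\eps(\Lambda,K,\eta,\theta)>0$ with the following property. Suppose that $\omega\le\eps$, that $\ell,R,\tau>0$ satisfy $R^2\le\tau\le1$ and $\tau\ell\le\eps R^3$, and that
\[
|u|\le K\ell^{3/2}|x|^{-3}\qquad\text{for }\ell\le|x|\le4R,\ -4\tau\le t<0 .
\]
Then $|u|\le\eta|x|^{-3/2}$ for $\theta\ell\le|x|\le\ell$ and $-\tau\le t<0$.
\end{prop}

\begin{proof}
Constants depend only on $\Lambda$ and $K$. Rescale so that $\ell=1$. Then $R^{-1}\le\tau R^{-3}\le\eps$. We work on the interval $-2\tau\le t<0$. By \eqref{reg},
\begin{equation}\label{neck}
|u|+|x||\nabla u|+|x|^2|u_t|\lesssim|x|^{-3}\qquad\text{for }2\le|x|\le2R .
\end{equation}
Define
\[
\mathsf e(t)=\int\chi_R^2\,e(u),\qquad D(t)^2=\int\chi_R^2u_t^2,\qquad W(t)=\int\chi_R^2|x|^2u_t^2 .
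\]
By \eqref{id1} and \eqref{neck},
\begin{equation}\label{eprime}
\mathsf e'=-D^2+O(R^{-5}).
\end{equation}

\textbf{Step 1: The energy at slow times.} We claim that for $2\le\rho\le R/2$ there is a finite union of intervals $\Sigma_\rho$ such that
\begin{equation}\label{slow}
|\Sigma_\rho|\lesssim\rho^{-9/4},\qquad\text{and}\qquad D(t)\le\rho^{-5/2}\ \Longrightarrow\ \mathsf e(t)\in\Sigma_\rho .
\end{equation}
Fix such a time and put $v=\chi_\rho u$. By \eqref{neck}, $\mathsf e(t)=E(v)+O(\rho^{-3})$ and
\[
-\Delta v=\chi_\rho f(u)\mu+g,\qquad\operatorname{supp}g\subset\overline{B_{2\rho}},\qquad\|g\|_{L^2}\lesssim\rho^{-5/2}.
\]
The error $g$ has size $\rho^{-3/2}$ in $\dot H^{-1}$, which is too large for our purpose. We remove it by setting $\psi=(-\Delta)^{-1}g$ and $\tilde u=v-\psi$. The Sobolev and trace inequalities give
\[
\|\nabla\psi\|_{L^2}+\|\psi\|_q\lesssim\rho^{-3/2},\qquad\|\psi\|_{3q}+\|\nabla\psi\|_q\lesssim\|\nabla^2\psi\|_{L^2}\lesssim\rho^{-5/2}.
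\]
Put $\delta=\rho^{-5/2}\ln\rho$ and $s=q(p-1)/(p-\frac13)$. Thus $s=\frac43$ if $d=4$ and $s=\frac{20}9$ if $d=5$. In both cases $d/3\le s\le q$. By \eqref{neck} and $p\ge\frac53$,
\[
\big\||v|^{p-1}\psi\big\|_{q'}\le\|v\|_s^{p-1}\|\psi\|_{3q}\lesssim\delta,\qquad\|\psi\|_q^p+\|\chi_\rho f(u)-f(v)\|_{q'}\lesssim\rho^{-3p/2}\lesssim\delta .
\]
Since $E'(\tilde u)=(\chi_\rho f(u)-f(\tilde u))\mu$, we obtain $\|E'(\tilde u)\|_{\dot H^{-1}}\lesssim\delta$. Taylor expansion at $\tilde u$ then gives $E(v)=E(\tilde u)+O(\rho^{-3})$.

Next let $\|DX\|_{L^\infty}\le1$. Subtracting a constant, we may assume that $|X|\le|x|$. Using $-\Delta\tilde u=\chi_\rho f(u)\mu$ and integrating by parts,
\[
S_{\tilde u}(X)=\int\Big[\big(f(v)-\chi_\rho f(u)\big)X\cdot\nabla v+\chi_\rho f(u)\,X\cdot\nabla\psi+\frac{|v|^q-|\tilde u|^q}q\dv_\Pi X\Big]d\mu .
\]
The first term is $O(\rho^{-d})$ by \eqref{neck}. The second is $O(\rho^{-5/2})$, since $\||x|\chi_\rho f(u)\|_{q'}\lesssim1$. The third is $\lesssim\|v\|_q\||v|^{p-1}\psi\|_{q'}+\|\psi\|_q^q\lesssim\delta$. So $\tilde u$ is $C\delta$-stationary, and its norm is bounded. Since $\frac94<\frac52$, Proposition \ref{sard} gives \eqref{slow}.

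\textbf{Step 2: The weighted dissipation.} The integral $\int\1_{\Sigma_\rho}(\mathsf e)\,\mathsf e'\,dt$ is a difference of two values of a primitive of $\1_{\Sigma_\rho}$. So \eqref{eprime} and \eqref{slow} give
\[
\int_{\{D\le\rho^{-5/2}\}}D^2dt\le\int\1_{\Sigma_\rho}(\mathsf e)\big(-\mathsf e'+CR^{-5}\big)dt\lesssim\rho^{-9/4}+\tau R^{-5}.
\]
By \eqref{neck}, $W\le\rho^2D^2+C\rho^{-3}$ for every $\rho\ge2$. Let $2\le M\le R/4$, and let $\rho$ run through the numbers $2^jM\le R/2$, $j\ge0$. If $D>M^{-5/2}$, then $W\lesssim M^2D^2$. If $(2\rho)^{-5/2}<D\le\rho^{-5/2}$, then $W\lesssim\rho^2D^2$. At the remaining times $W\lesssim R^{-3}$. Therefore
\begin{equation}\label{Wb}
\int_{-2\tau}^0W\,dt\lesssim M^2\omega+\sum_\rho\rho^2\big(\rho^{-9/4}+\tau R^{-5}\big)+\tau R^{-3}\lesssim M^2\eps+M^{-1/4}.
\end{equation}

\textbf{Step 3: The second moment.} Put
\[
\mathsf I(t)=\int\chi_R^2|x|^2e(u)-\frac32\int\chi_R^2u^2 .
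\]
By \eqref{id1} and \eqref{neck},
\[
\mathsf I'=-W-2\int\chi_R^2u_t\Big(x\cdot\nabla u+\frac32u\Big)+O(R^{-3}).
\]
Apply \eqref{id4} with $X=\chi_R^2x$ and \eqref{id2} with $\phi=\chi_R^2$. Since $d/q=\frac32$, all terms without a derivative of $\chi_R$ cancel. So the last integral is $O(R^{-3})$, and $\mathsf I'=-W+O(R^{-3})$. At the final time,
\[
\limsup_{t\uparrow0}\mathsf I(t)\le\int\chi_M^2|x|^2d\nu+CM^{-1}\lesssim M^2\eps+M^{-1}.
\]
Integrating backwards and using \eqref{Wb}, we get $\mathsf I(t)\le C(M^2\eps+M^{-1/4})$ on $[-2\tau,0)$.

For a lower bound we apply \eqref{id3} with $\phi=\chi_R^2|x|^2$:
\[
\mathsf I=\Big(\frac12-\frac1q\Big)\int\chi_R^2|x|^2|\nabla u|^2+\Big(\frac5q-\frac32\Big)\int\chi_R^2u^2-\frac1q\int\chi_R^2|x|^2uu_t+O(R^{-1}).
\]
Here $\frac5q\ge\frac32$. Splitting at $|x|=M$ shows that the third integral is $O(M^3D+M^{-1})$. With Hardy's inequality $\int(\chi_Ru)^2\lesssim\int|x|^2|\nabla(\chi_Ru)|^2$ we conclude that
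\begin{equation}\label{mom}
\int_{B_R}\big(|x|^2|\nabla u|^2+u^2\big)dx\lesssim M^2\eps+M^{-1/4}+M^3D(t).
\end{equation}

Let $\theta\le|x|\le1$ and $-\tau\le t<0$. At some time in $[t-\theta^2/4,t]$ we have $D^2\le4\eps\theta^{-2}$. Choosing $M$ large and then $\eps$ small makes the right side of \eqref{mom} at that time as small as we wish. Lemma \ref{epsreg}, rescaled to $Q_{\theta/2}(x,t)$, gives $|u(x,t)|\le\eta$.
\end{proof}

\section{A priori estimate in the outer region}\label{s5}

We return to the normalization of Subsection \ref{norm}. Constants depend only on $\Lambda$. By H\"older's inequality,
\begin{equation}\label{mass}
\int_{B_a}|u|^pd\mu\lesssim a^{3/2}.
\end{equation}
Let $F=\1_{Q_1}f(u)\mu$. By \eqref{mass} and \eqref{away}, $F$ has total mass $o(1)$. The function $h=u-\Gamma*F$ is caloric in $Q_1$ and is $o(1)$ in $L^1(Q_1)$. Hence
\begin{equation}\label{duh}
u=h+\Gamma*F\ \text{ in }Q_1,\qquad\|h\|_{C^1(\overline{Q_{1/2}})}=o(1).
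\end{equation}

For $j\in\{2,4\}$, a small $\ell_0>0$ and $0<\tau\le1$, put $\ell_\tau(t)=\ell_0\max\{|t|,\tau\}^j$. We consider the property
\begin{equation}
|u(x,t)|\le\eta|x|^{-3/2}\qquad\text{for }\ell_\tau(t)\le|x|\le2,\ -4\le t<0.\tag{$H_\tau$}
\end{equation}

\begin{lemma}\label{out}
There is $\eta=\eta(\Lambda)>0$ with the following property. If $\ell_0$ is small, and then $r$ is small enough independently of $\tau$, then $(H_\tau)$ implies
\[
|u(x,t)|\lesssim\ell_0+\ell_\tau(t)^{3/2}|x|^{-3}\qquad\text{in }Q_{1/2}\cap\{|x|\ge\ell_\tau(t)\}.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_\tau$. This function is $1$-Lipschitz, and
\begin{equation}\label{ell}
\ell(s)\lesssim\ell(t)+\ell_0(t-s)^2\qquad\text{for }-4\le s\le t<0 .
\end{equation}
Let $\zeta$ be the product of $\chi(x)$ and a cut-off in time, with $\zeta=1$ on $Q_1$ and $\zeta=0$ outside $Q_2$. Then $v=\zeta u$ satisfies
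\[
v=\Gamma*\big(\zeta_tu-2\nabla\zeta\cdot\nabla u-u\Delta\zeta\big)+\Gamma*\big(|u|^{p-1}v\mu\big).
\]
The first term is $o(1)$ in $L^\infty$, by \eqref{small}, \eqref{away} and $3>\frac52$. We take $r$ so small that this term and $h$ are at most $\ell_0$.

Put $m(x,t)=\ell_0|x|^{-1/2}+\ell(t)|x|^{-5/2}$, and let $A$ be the supremum of $|v|/m$ over $\{|x|\ge\ell(t)\}$. It is finite by $(H_\tau)$, which also gives $|v|\lesssim m$ for $\ell\le|x|\le2\ell$. Let $2\ell(t)\le|x|\le2$. By \eqref{mass} and Lemma \ref{conv}, the source in $\{|y|<\ell(s)\}$ contributes at most $C(\ell_0+\ell(t)^{3/2}|x|^{-3})\lesssim m$. The remaining source is bounded by $\eta^{p-1}A|y|^{-\kappa}m\1_{B_2}\mu$. By \eqref{stat} and \eqref{ell},
\[
\Gamma*\big(|y|^{-\kappa}m\1_{Q_2}\mu\big)\lesssim m+\ell_0\int_{-4}^t(t-s)^{-1/2}ds\int_{B_2}|y|^{-\kappa-5/2}d\mu\lesssim m .
\]
Thus $A\le C+C\eta^{p-1}A$, and $A\lesssim1$ for small $\eta$.

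Consequently $|f(u)|\lesssim\ell_0^p|y|^{-p/2}+(\ell(s)|y|^{-5/2})^p$ in $Q_1\cap\{|y|\ge\ell(s)\}$. We insert this into \eqref{duh}. The first summand contributes $O(\ell_0)$ by \eqref{stat}, since $p/2<\kappa$. The second summand and the source in $\{|y|<\ell(s)\}$ are covered by Lemma \ref{conv}. This proves the estimate for $|x|\ge2\ell(t)$. For $\ell(t)\le|x|\le2\ell(t)$ it follows from $(H_\tau)$.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{s6}

\subsection{Induction over dyadic times}\label{ind}
Fix $\eta$ from Lemma \ref{out}, and put $\tau_0=2^{-10}$ and $C_0=2\cdot144^4$. Let $j\in\{2,4\}$. Suppose that there is $K=K(\Lambda)$ such that, for small $\ell_0$, then small $r$, and all $\tau\le\tau_0$, the property $(H_\tau)$ implies
\begin{equation}\label{need}
|u|\le K\big(\ell_0\tau^{j/2-1}+\ell^{3/2}|x|^{-3}\big)\qquad\text{for }\ell:=C_0\ell_0\tau^j\le|x|\le\tau,\ -4\tau\le t<0 .
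\end{equation}
We claim that $(H_\tau)$ then holds for all $\tau=2^{-k}\tau_0$, for suitable $\ell_0$ and $r$.

Let $\eps$ be given by Proposition \ref{reduce} for the constants $65K$, $\eta$ and $\theta=1/(16C_0)$. Choose $\ell_0\le\eps^2$ small, with $64C_0\ell_0\le\eps$. Then choose $r$ so small that $\omega\le\eps$ and that $(H_{\tau_0})$ holds, which is possible by \eqref{away}.

Assume $(H_\tau)$ and define $R$ by $\eps R^3=\tau\ell$. Then $4R\le\tau$, so $R^2\le\tau$. Moreover
\[
\ell^{3/2}R^{-3}=\eps\ell^{1/2}\tau^{-1}\ge\eps\ell_0^{1/2}\tau^{j/2-1}\ge\ell_0\tau^{j/2-1}.
\]
Hence \eqref{need} gives $|u|\le65K\ell^{3/2}|x|^{-3}$ for $\ell\le|x|\le4R$. Since $\theta\ell\le\ell_0(\tau/2)^j$, Proposition \ref{reduce} yields $(H_{\tau/2})$. This proves the claim. Letting $\tau\to0$ in Lemma \ref{out}, we obtain
\begin{equation}\label{final}
|u(x,t)|\lesssim\ell_0+\ell(t)^{3/2}|x|^{-3}\qquad\text{in }Q_{1/2}\cap\{|x|\ge\ell(t)\},\qquad\ell(t):=\ell_0|t|^j .
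\end{equation}
For $j=2$ the hypothesis \eqref{need} is contained in Lemma \ref{out}. This proves part \eqref{m1} of Theorem \ref{main}.

\subsection{The lower bound}\label{low}
Assume \eqref{final} for $j=2$ or $j=4$. By \eqref{nu}, $\int\chi_{\sqrt{|t|}}^2\,e(u(t))\to e_0>0$ as $t\uparrow0$. By \eqref{final} and \eqref{reg}, the integral of $|\nabla u|^2$ over $\{M\ell(t)\le|x|\le2\sqrt{|t|}\}$ is $O(M^{-3}+|t|^{3/2})$. So for a fixed large $M$ and all small $|t|$,
\begin{equation}\label{core}
\int_{B_{M\ell(t)}}|\nabla u(x,t)|^2dx\ge e_0 .
\end{equation}
Let $c>0$ be small, and suppose that $|u(\cdot,t)|\le c\ell^{-3/2}$ on $B_{1/2}$, where $\ell=\ell(t)$ and $|t|$ is small. Duhamel's formula for $\chi_{1/4}u$ and \eqref{away} show that the supremum $A(t')$ of $|u|$ over $B_{1/2}\times[t,t']$ satisfies
\[
A(t')\le c\ell^{-3/2}+C+C(t'-t)^{\kappa/2}A(t')^p .
\]
By continuity, $A(t+\ell^2)\le3c\ell^{-3/2}$. Then \eqref{reg} gives $|\nabla u|\lesssim c\ell^{-5/2}$ on $B_{M\ell}$ at time $t+\ell^2$. For small $c$ this contradicts \eqref{core}.

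Thus $\sup_{B_{1/2}}|u(\cdot,t)|>c\ell(t)^{-3/2}$. By \eqref{final}, such values occur only in $B_{C\ell(t)}$. For $j=2$ this is part \eqref{m2}.

\subsection{The final profile}
Write $F=F_0+F_1$, where $F_1$ is the restriction of $F$ to $\{|y|\le|s|\}$. By \eqref{final} with $j=2$, the part $F_0$ has bounded density with respect to $\mu\,ds$. Hence $\Gamma*F_0(\cdot,0)\in C^\alpha$ for every $\alpha<1$. By \eqref{final} and \eqref{mass}, $F_1(\cdot,s)$ has mass $O(|s|^3)$. Since $|\nabla^k\Gamma(\cdot,|s|)|\lesssim|s|^{-(5+k)/2}$, it follows that $\Gamma*F_1(\cdot,0)\in C^2$. With \eqref{duh} this proves part \eqref{m3}, and $u^*(0)=h(0,0)+\Gamma*F(0,0)$.

We also need a space-time version. Put $\varrho(x,t)=|x|+|t|^{1/2}$, and let $\mathsf m(a)$ be the mass of $|F|$ in $\{\varrho\le a\}$. If $\varrho(x,t)\le a$ and $\varrho(y,s)\ge4a$, then
\[
|\Gamma(x-y,t-s)-\Gamma(y,-s)|\lesssim|x|\varrho(y,s)^{-6}+|t|\varrho(y,s)^{-7}.
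\]
So for $\varrho(x,t)\le a\le\frac18$, with $\lambda$ running over powers of $2$,
\begin{equation}\label{diff}
\begin{aligned}
|u(x,t)-u^*(0)|\lesssim{}&o(1)(|x|+|t|)+\sum_{\lambda\ge a}\Big(\frac{|x|}{\lambda^6}+\frac{|t|}{\lambda^7}\Big)\mathsf m(\lambda)+\sum_{\lambda\le8a}\frac{\mathsf m(\lambda)}{\lambda^5}\\
&+\Gamma*\big(\1_{\{\varrho\le4a\}}|F|\big)(x,t).
\end{aligned}
\end{equation}
We know that $\mathsf m(\lambda)\le C\lambda^6$. Take $a=\varrho(x,t)$ small and $|x|\ge|t|$. By \eqref{final}, \eqref{stat} and Lemma \ref{conv} with the constant scale $256\ell_0a^4$, the last term is $O(a+a^6|x|^{-3})$. Hence
\begin{equation}\label{hol}
|u(x,t)-u^*(0)|\le C\big(\varrho(x,t)^{4/5}+|t|^3|x|^{-3}\big)\qquad\text{for }|x|\ge|t|\text{ and small }\varrho(x,t).
\end{equation}

\subsection{The case of a vanishing profile}
Let $u^*(0)=0$. Then \eqref{hol} and the bound on $F_1$ give $\mathsf m(\lambda)\le C(\lambda^{d+2+4p/5}+\lambda^8)\le C\lambda^{22/3}$ for small $\lambda$. Both estimates gain a positive power of the scaling factor when $r$ is decreased further. Thus
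\begin{equation}\label{van}
\mathsf m(\lambda)\le o(1)\lambda^{22/3},\qquad|u(y,s)|\le o(1)\big(\varrho^{4/5}+|s|^3|y|^{-3}\big)\ \text{ in }Q_1\cap\{|y|\ge|s|\}.
\end{equation}

We verify \eqref{need} for $j=4$. Assume $(H_\tau)$, let $\ell\le|x|\le\tau$ and $-4\tau\le t<0$, and use \eqref{diff} with $a=3\sqrt\tau$. By \eqref{van}, the first three terms are $o(1)\tau$, uniformly in $\tau$. In the last term we have $|s|\le144\tau$, so $\ell_\tau(s)\le\ell/2$.

By \eqref{van} and \eqref{stat}, the region $144\tau\le|y|\le12\sqrt\tau$ contributes
\[
o(1)\big(\tau^{2p/5+\kappa/2}+\tau^\kappa\big)=o(1)\tau .
\]
For $\ell/2\le|y|\le144\tau$, Lemma \ref{out} gives $|u|\lesssim\ell_0+\ell^{3/2}|y|^{-3}$. By \eqref{mass}, \eqref{stat} and Lemma \ref{conv} with the constant scale $\ell/2$, the region $|y|\le144\tau$ contributes at most $C(\Lambda)(\ell_0\tau+\ell^{3/2}|x|^{-3})$.

For $r$ so small that the terms $o(1)$ are below $\ell_0$, this is \eqref{need}. Subsections \ref{ind} and \ref{low} with $j=4$ now give part \eqref{m4}. The proof of Theorem \ref{main} is complete. \qed

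\begin{proof}[Proof of Corollary \ref{cor}]
If the energy does not tend to $-\infty$, the energy identity shows that $u_t$ is square integrable on $\R^5\times(0,T)$. Since $u(\cdot,7T/8)\in\dot H^1$, Lemma \ref{epsreg} at the scale $\sqrt T/4$ bounds $u$ outside a large ball, up to time $T$. So the blow-up set is compact, and it is nonempty because $T$ is maximal. By Theorem \ref{main}\eqref{m1} its points are isolated. Parts \eqref{m2} and \eqref{m3} give the rate and $u^*\in L^\infty$.

Outside a large ball, $u$ is bounded and $u(\cdot,t)-u(\cdot,0)$ is bounded in $L^2$. So $u(\cdot,t)$ is bounded in $L^{10/3}$ there, and Lemma \ref{bdd} gives the same bound inside the ball. In the case \eqref{B} we also have $\|u\|_q^q\lesssim\|\nabla u\|_{L^2}\|u\|_{L^{10/3}}^{5/3}$. In both cases the energy inequality now bounds $\|\nabla u\|_{L^2}$, so $u^*\in\dot H^1$. The bounded solution with initial value $u^*$ at time $T$ is the required continuation, because $u(\cdot,t)\to u^*$ in $L^2_{\rm loc}$.
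\end{proof}

\appendix

\section{Semialgebraic approximation}\label{A}

A subset of $\R^m$ has \emph{complexity} at most $D$ if it is a Boolean combination of $D$ polynomial inequalities of degree at most $D$. The complexity of a function is that of its graph. We use the following classical facts; see \cite{BCR} and \cite[Chapters 4 and 5]{YC}.
\begin{itemize}
\item A set defined by a fixed first-order formula from sets of bounded complexity has bounded complexity. Such a set has boundedly many connected components.
\item A semialgebraic function of one variable is smooth outside a finite set.
\item If $Z\subset[0,1]^m$ has complexity at most $D$, then any two points of a component of $Z$ are joined in $Z$ by a path of length at most $C(m,D)$. The $t$-neighbourhood of $\partial Z$ has measure at most $C(m,D)t$ for $t<1$.
\end{itemize}

The next lemma combines piecewise polynomial interpolation with a decomposition into cells of bounded complexity, in the spirit of \cite{CEGS}. What matters is that $c_m$ does not depend on $D$ or $k$.

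\begin{lemma}\label{cells}
Let $A_i\subset[0,1]^m$ and $h_i:[0,1]^m\to[-1,1]$, $i\le M$, have complexity at most $D$. Let $k\ge1$ and $0<\tau<\frac12$. Then there are at most $C(M\tau^{-1/k})^{c_m}$ disjoint cells $U$ of complexity at most $C$, covering $[0,1]^m$ up to measure $C\tau$, such that:
\begin{enumerate}
\item each $U$ is contained in or disjoint from each $A_i$;
\item on each $U$, every $h_i$ is uniformly within $C\tau$ of a linear space $\mathcal L_U$ of functions of complexity at most $C$;
\item for $m\ge1$, $U=\{(x,y):x\in U',\ \alpha(x)<y<\alpha'(x)\}$, and the elements of $\mathcal L_U$ are polynomials of degree less than $k$ in the last variable $y$.
\end{enumerate}
Here $C=C(m,D,k)$, while $c_m$ depends only on $m$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. For each $i$ and $x\in[0,1]^{m-1}$ there are boundedly many \emph{break points} in $[0,1]$, including $0$ and $1$, between which $\1_{A_i}(x,\cdot)$ is constant, $h_i(x,\cdot)$ is $C^{k+1}$, and the first $k+1$ derivatives of $h_i(x,\cdot)$ keep their signs. The break points can be listed as functions of $x$ of bounded complexity. By monotonicity and induction on $j\le k$, we have $|\partial_y^jh_i|\le Cs^{-j}$, where $s$ is the distance from $y$ to the break points.

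Put $\tau'=\tau/M$. Around each break point add the points at distances $\tau'(1+\tau^{1/k})^j\le2$, $j\ge0$, truncated to $[0,1]$. In total we get $M'\le CM^2\tau^{-2/k}$ functions of $x$, which we call \emph{knots}. Discard the intervals between consecutive knots that lie within $\tau'$ of a break point. Their total length is at most $C\tau$. Any other such interval has length at most $\tau^{1/k}$ times its distance to the break points. On it, every $h_i(x,\cdot)$ is within $C\tau$ of its Lagrange interpolant at $k$ equally spaced interior nodes.

Apply the induction hypothesis to the sets $\{\alpha<\alpha'\}$ and the functions $h_i\big(x,\alpha+\frac j{k+1}(\alpha'-\alpha)\big)$, for all $i\le M$, $1\le j\le k$ and all pairs of knots $\alpha,\alpha'$. On each resulting cell $U'$ the order of the knots is fixed. Take as cells the retained bands over $U'$ between consecutive knots $\alpha<\alpha'$. Let $\mathcal L_U$ consist of the polynomials of degree less than $k$ in $(y-\alpha)/(\alpha'-\alpha)$ with coefficients in $\mathcal L_{U'}$. The assertions follow with $c_m=5c_{m-1}+2$.
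\end{proof}

We now consider families of functions that depend on a small $\delta$ and possibly on other data. All constants are uniform in the family. A quantity is \emph{moderate} if it is bounded by a fixed power of $1/\delta$. The functions are defined on boxes of dimension at most $m$, whose sides and their inverses are moderate.

For $\gamma>0$, a moderate function $F$ has \emph{order} at most $\gamma$ if for every $L$ there is $D$ such that, for all small $\delta$,
\[
\Big\|F-\sum_{j\le\delta^{-\gamma}}R_j\Big\|_{L^1}\le\delta^L,
\]
where the \emph{pieces} $R_j$ have complexity at most $D$ and the sets $\{R_j\ne0\}$ are disjoint. By truncation we may assume $|R_j|\le\sup|F|$.

\begin{lemma}\label{rules}
There is $c=c(m)$ with the following property. If $F_1,\dots,F_M$ have order at most $\gamma$ and $M\le\delta^{-\gamma}$, then each of the following functions has order at most $c\gamma$:
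\begin{enumerate}
\item[(i)] a linear combination of the $F_i$ with moderate coefficients;
\item[(ii)] $F_1F_2$, $|F_1|^s$ and $|F_1|^sF_1$, for a fixed rational $s>0$;
\item[(iii)] the integral of $F_1$ over some of its variables;
\item[(iv)] $G(a,F_1(a),\dots,F_M(a))$, provided that $G(a,v)$ and its Lipschitz constant in $v$ are moderate for moderate $v$, and that $G(a,v(a))$ has order at most $\gamma$ whenever the coordinates of $v(a)$ are moderate and of bounded complexity.
\end{enumerate}
\end{lemma}

\begin{proof}
All four operations are H\"older continuous in $L^1$ on moderate functions, with moderate constants. So we may replace each $F_i$ by a sum of pieces, with a sufficiently large $L$. Then (ii) is immediate.

For the other assertions, rescale to the unit cube and apply Lemma \ref{cells} to all the normalized pieces and the sets where they are nonzero. We take $\tau=\delta^{L'}$ with $L'$ large, and $k\ge L'/\gamma$. This gives at most $\delta^{-c\gamma}$ cells $U$, and the uncovered set is negligible.

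On each $U$ a linear combination of the $F_i$ is close to a single element of $\mathcal L_U$. This proves (i). The integral in the last variable of an element of $\mathcal L_U$, extended by zero, has bounded complexity. Summing over $U$ by (i), and repeating for each variable, proves (iii). Finally, each $F_i\1_U$ has bounded complexity, so $G(a,F_1\1_U,\dots,F_M\1_U)$ has order at most $\gamma$. Restricting its pieces to $U$ and collecting them over all $U$ proves (iv).
\end{proof}

\begin{lemma}\label{values}
Let $\mathcal Q\subset\R^N$ be a fixed cube and let $C_1\ge1$. Suppose that $g\in C^1(\mathcal Q)$, that $h\ge0$ is uniformly Lipschitz and of order at most $\gamma$, and that $|\nabla g|\lesssim h$. If $c\gamma\le1$, then $g(\{h\le C_1\delta\})$ is covered by $O(\delta^{-c\gamma})$ intervals of length $\delta$.
\end{lemma}

\begin{proof}
By Lemma \ref{rules}, $H=3C_1\delta-h$ is within $\delta^L$ in $L^1$ of a sum of at most $\delta^{-c\gamma}$ pieces $R_j$, with $L$ large. Put $Z_j=\{R_j>0\}$, $t=\delta^{N+2}$ and $Z_j^\circ=\{a:B_t(a)\subset Z_j\}$.

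On $Z_j^\circ$ we have $h\le4C_1\delta$. Otherwise $H\le-\delta/2$ on a ball of radius $t$ on which $R_j>0$, which is impossible for large $L$. Each $Z_j^\circ$ has boundedly many components, of bounded inner diameter. So $g(Z_j^\circ)$ is covered by boundedly many intervals of length $\delta$.

If $h(a)\le C_1\delta$, then $H\ge\delta$ on $B_{c'\delta}(a)\cap\mathcal Q$ for some $c'>0$, and this set has measure $\gtrsim\delta^N$. Up to measure $\delta^{L-1}$ it is contained in $\bigcup_jZ_j$. Also $\sum_j|Z_j\setminus Z_j^\circ|\lesssim\delta^{-1}t=\delta^{N+1}$. So $B_{c'\delta}(a)$ meets some $Z_j^\circ$, and $g(a)$ is within $O(\delta)$ of $g(Z_j^\circ)$.
\end{proof}

\section{Convolution estimates}

Here $n=5$. Since $\int_0^\infty\Gamma(x,t)\,dt=c|x|^{-3}$ and $d=3+\kappa$, sources with a time-independent majorant are handled by
\begin{equation}\label{stat}
\int\frac{|y|^{-\kappa-a}}{|x-y|^3}\,d\mu(y)\lesssim|x|^{-a}\quad(0<a<3),\qquad\int_{B_b}\frac{|y|^{-a}}{|x-y|^3}\,d\mu(y)\lesssim b^{\kappa-a}\quad(0\le a<\kappa).
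\end{equation}

\begin{lemma}\label{conv}
Let $\ell>0$ be $1$-Lipschitz on $[-4,0)$ and satisfy \eqref{ell} with some $\ell_0\in[0,1]$; for constant $\ell$ we take $\ell_0=0$. Let $g\ge0$ vanish for $s<-4$ and satisfy
\[
\int g(y,s)\,d\mu(y)\lesssim\ell(s)^{3/2},\qquad g(y,s)\lesssim\ell(s)^{3/2}|y|^{-d}\ \text{ for }|y|\ge\ell(s).
\]
Then $\Gamma*(g\mu)(x,t)\lesssim\ell_0+\ell(t)^{3/2}|x|^{-3}$ for $2\ell(t)\le|x|\le2$. The hypotheses hold for $g=(\ell|y|^{-5/2})^p\1_{\{|y|\ge\ell\}}$, and hence for $g=(\ell^{3/2}|y|^{-3})^p\1_{\{|y|\ge\ell\}}$.
\end{lemma}

\begin{proof}
By \eqref{ell}, $\ell(s)^{3/2}\lesssim\ell(t)^{3/2}+\ell_0(t-s)^3$. In the region $|x-y|\le|x|/8$, $t-s\le|x|^2/16$ we have $\ell(s)\le5|x|/8\le|y|$. This region contributes at most $C|x|^{\kappa-d}(\ell(t)^{3/2}+\ell_0|x|^6)$, and $\kappa-d=-3$. Elsewhere $\Gamma\lesssim(|x|^2+t-s)^{-5/2}$, and
\[
\int_{-4}^t\frac{\ell(t)^{3/2}+\ell_0(t-s)^3}{(|x|^2+t-s)^{5/2}}\,ds\lesssim\ell(t)^{3/2}|x|^{-3}+\ell_0 .
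\]
The last assertion follows from $(\ell|y|^{-5/2})^p=\ell^{3/2}|y|^{-d}(\ell/|y|)^{p-3/2}$ and $p>\frac32$.
\end{proof}

\end{document}
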